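\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ag}[1]{\langle#1\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Homogenization on the spectrum]{Homogenization on the spectrum for planar quasicrystals with arbitrary Diophantine frequencies}
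\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider second-order elliptic systems in divergence form with symmetric, real-analytic, quasi-periodic coefficients. In the plane, for \emph{every} Diophantine choice of at most four frequencies, we prove that the spectrum near zero is purely absolutely continuous for every phase. The same holds in $\R^d$ for $d+1$ frequencies. No frequency is discarded and the contrast is arbitrary, so the theorem applies to media with five-, eight- or twelve-fold symmetry and to twisted bilayers. For scalar equations we deduce that spectral measures homogenize in total variation at the rate $\e^2$, up to logarithms, and that the wave equation homogenizes locally in space, uniformly for all times.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the bottom of the spectrum of the operators
\begin{equation}
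\cL_\e=-\operatorname{div}(A(\cdot/\e)\nabla),\qquad A(y)=B(My+\theta),\qquad \e>0,
\end{equation}
on $L^2(\R^d;\C^m)$. Here $B$ is a function on $\T^N=(\R/2\pi\Z)^N$ with values in the real $dm\times dm$ matrices, and $\theta\in\T^N$ is a phase. The real $N\times d$ matrix $M$ has rank $d$, and its rows are the frequencies of the medium. Our hypotheses are the following.

(i) Symmetry and ellipticity: $B=B^T$ and $\mu\le B\le\mu^{-1}$ for some $\mu>0$.

(ii) Analyticity: the Fourier coefficients satisfy $|\widehat B(k)|\le C_0e^{-\rho|k|}$ for some $\rho>0$.

(iii) Diophantine condition: for some $c_0,\tau>0$,
\begin{equation}\label{dioph}
|M^Tk|\ge c_0|k|^{-\tau}\qquad\text{for all }k\in\Z^N\setminus\{0\}.
\end{equation}

(iv) Number of frequencies: either $N\le d+1$, or $N=d+2$ and four of the rows of $M$ lie in a common two-dimensional subspace.

\noindent For $d=2$, condition (iv) just says that $N\le4$. Our aim is to show that, for a \emph{prescribed} matrix $M$ of this kind, the low-energy spectrum has the same type as in a homogeneous medium, and that homogenization holds on the spectrum itself.

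We first recall what is known. Quantitative almost-periodic homogenization began with Kozlov \cite{Koz}, who constructed bounded correctors under \eqref{dioph}. It was extended to wider classes of coefficients in \cite{Shen,AS,AGK,SZ}. Zhuge \cite{Zh} proved convergence rates and uniform boundary Lipschitz estimates for $\cL_\e+\lambda$, $\lambda\ge0$, with coefficients almost periodic in the sense of Weyl. Recently Niu, Wang, Xu and Zhuge \cite{NWXZ} obtained the Lipschitz estimate for arbitrary $M$. All these results concern spectral parameters below the spectrum or at its edge. Inside the spectrum, the periodic theory relies on the Floquet--Bloch decomposition \cite{Ku}, which is unavailable here.

As a substitute, Benoit and Gloria \cite{BG} used approximate Bloch waves to homogenize the wave equation on long but finite time intervals. Duerinckx and Gloria \cite{DG} then showed, under \eqref{dioph} and for Gevrey $B$, that an eigenfunction with small eigenvalue $\lambda$ must be spread over a length $\exp(\lambda^{-\sigma})$. They expect that no such eigenfunction exists, and record the continuity of the lower spectrum as an open problem.

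More is known for quasi-periodic Schr\"odinger operators. In dimension one, Eliasson \cite{El} proved pure absolute continuity at high energy for every Diophantine frequency. In dimension two, Karpeshina and Shterenberg \cite{KS} treated trigonometric polynomials with frequencies in $\Z^2+s\Z^2$, $s$ Diophantine. They showed that the absolutely continuous spectrum contains a half-line, without excluding singular spectrum there. In general dimension, Karpeshina, Parnovski and Shterenberg \cite{KPS} obtained this conclusion for almost every $M$, and Shi \cite{Shi} excluded low-energy eigenvalues for small potentials and a large set of frequencies. The last two works build on the method of Bourgain \cite{Bou,JLS}, which discards at every scale a set of frequencies depending on the coefficients. It therefore gives no information on a given $M$. In particular it misses quasicrystals with rotational symmetry and twisted bilayers, whose frequency matrices form a null set.

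\subsection{Main results}
Our first theorem solves the problem of \cite{DG} under (i)--(iv), and also excludes singular continuous spectrum.

\begin{theorem}[Absolute continuity of the lower spectrum]\label{thm_ac}
Suppose that {\rm(i)--(iv)} hold. There is $\lambda_*>0$, depending only on $m,\mu,C_0,\rho$ and $M$, such that for every $\theta\in\T^N$ and every $\e>0$ the spectrum of $\cL_\e$ in $[0,\lambda_*\e^{-2})$ is purely absolutely continuous.
\end{theorem}

Let $\cL_0=-\operatorname{div}(\widehat A\nabla)$ be the homogenized operator; see \eqref{Ahat}. Classical homogenization says that $\phi(\cL_\e)\to\phi(\cL_0)$ for a fixed continuous $\phi$. The next theorem is uniform over all bounded Borel functions.

\begin{theorem}[Homogenization in total variation]\label{thm_tv}
Suppose that {\rm(i)--(iv)} hold and $m=1$. Let $\hat f,\hat g\in C_c^\infty(\R^d)$. Then, for $0<\e<1/2$,
\begin{equation}\label{tv}
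\sup_{\norm{\phi}_\infty\le1}\big|\ag{g,\phi(\cL_\e)f}-\ag{g,\phi(\cL_0)f}\big|\le C\e^2|\log\e|^{C},
\end{equation}
where $\phi$ ranges over Borel functions and $C$ is independent of $\e$ and $\theta$.
\end{theorem}

One may take for $\phi$ the indicator of any Borel set, or $\cos(t\sqrt{\cdot})$ for any $t$.

\begin{corollary}[Homogenization of waves for all times]\label{cor_wave}
Under the same hypotheses, for every $f\in L^2(\R^d)$ and every ball $\Omega$,
\begin{equation}
\lim_{\e\to0}\ \sup_{t\in\R}\norm{\cos(t\sqrt{\cL_\e})f-\cos(t\sqrt{\cL_0})f}_{L^2(\Omega)}=0.
\end{equation}
\end{corollary}

\subsection{Strategy of proof}
The operator $\cL_1$ acts on plane waves with wave vectors $\xi+M^Tk$, $k\in\Z^N$, through an infinite matrix $H(\xi)$. At a given energy and a given scale, the resonant wave vectors lie in a thin semi-algebraic set $Y\subset\R^d$. The proof has three steps.

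(1) If $Y$ contains no short segment, then at most $K^\beta$ of the points $\xi+M^Tk$, $|k|\le K$, lie in $Y$, with $\beta<1$ and up to a factor depending on the complexity of $Y$ (Section \ref{sec_count}). In the plane we split these points into convex polygons and extend Jarn\'ik's bound \cite{Ja} to projections of $\Z^4$. This replaces the removal of frequencies.

(2) The sublinear count and Cartan's lemma show that the resonant set at the next scale contains only much shorter segments, which closes an induction (Section \ref{sec_msa}). This scheme is due to Bourgain, Goldstein and Schlag \cite{BGS}. The idea of using the absence of segments at a fixed Diophantine frequency comes from Bourgain and Kachkovskiy \cite{BK}. We measure resonance by a least-squares quantity, which avoids the analysis of boundary layers in $\Z^N$.

(3) We deduce absolute continuity directly (Section \ref{sec_ac}). The usual route constructs Bloch waves by localizing $H(\xi)$, and it requires removing frequencies again. Instead we show that, at resolution $\delta$, the spectral measure agrees with that of a truncation of $H(\xi)$ of size $(\log1/\delta)^C$. The latter is built from few algebraic functions, so most of it has a density of controlled variation. Hence the Poisson regularizations of the spectral measure converge in $L^1$.

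\subsection{Further results and discussions}
Table \ref{tab} lists planar media to which the theorems apply; we identify $\R^2$ with $\C$. Condition \eqref{dioph} follows from Liouville's inequality in the algebraic cases, and from the Borel--Cantelli lemma for almost every angle. An explicit example is $A(y)=(6+\sum_{j=0}^4\cos(\zeta^j\cdot y))I$ with $\zeta=e^{2\pi i/5}$. Adding one frequency transverse to the plane gives three-dimensional media that also satisfy (iii) and (iv).

\begin{table}[h]
\caption{Planar media with four frequencies}\label{tab}
\begin{tabular}{|l|l|l|}
\hline
Medium & Frequencies & \eqref{dioph} holds for\\
\hline
$n$-fold quasicrystal & $1,\zeta,\zeta^2,\zeta^3$, $\zeta=e^{2\pi i/n}$ & $n=5,8,10,12$\\
Twisted bilayer & $1,i,e^{i\vartheta},ie^{i\vartheta}$ & a.e.\ $\vartheta$; algebraic $e^{i\vartheta}\notin\mathbb Q(i)$\\
Two scales & $1,i,s,is$ & irrational non-Liouville $s$\\
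\hline
\end{tabular}
\end{table}

Condition (iv) is used only in Section \ref{sec_count}. We do not know whether Theorem \ref{thm_ac} holds for every Diophantine $M$ without it. In particular, seven-fold planar media and icosahedral media, which have $N=6$, are not covered.

Constants $C,c>0$ may change from line to line and may depend on $m,\mu,C_0,\rho,M$. In Sections \ref{sec_pre}--\ref{sec_msa}, a constant $C$ in a power $D^C$ or $L^C$ depends only on $d$ and $N$. No constant depends on $\theta$, on the energy or on a scale. Inner products are antilinear in the first argument, and the Fourier transform is unitary.

\section{Preliminaries for quasi-periodic homogenization}\label{sec_pre}

\subsection{The operator in Fourier variables}
Since $\cL_\e$ is unitarily equivalent to $\e^{-2}\cL_1$, we work with $\cL=\cL_1$. For $k\in\Z^N$, let $|k|$ be the maximum norm and $Q_L=\{k:|k|\le L\}$. For $\xi\in\R^d$ put
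\[
\xi_k=\xi+M^Tk .
\]
For a finitely supported $u:\Z^N\to\C^m$ let $(\sD u)(k)=\xi_k\otimes u(k)$. Let $\cB$ be convolution with $\widehat B$, so that $\mu\le\cB\le\mu^{-1}$ on $\ell^2$. Set $H=H(\xi)=\sD^*\cB\sD$. This is a Hermitian matrix whose $m\times m$ blocks are quadratic polynomials in $\xi$, and
\begin{equation}\label{Hbound}
|H(\xi)(k,l)|\le C|\xi_k||\xi_l|e^{-\rho|k-l|},\qquad H(\xi_n)(k,l)=H(\xi)(k+n,l+n).
\end{equation}
We apply $H$ only to finitely supported sequences, and write $H_L$ for its compression to $Q_L$.

Fix $0<\gamma_*<\min(1,\rho/2)$ with $\sum_k|\widehat B(k)|(e^{\gamma_*|k|}-1)\le\mu/2$. Conjugation by $e^{\gamma_*|k|}$ changes $\cB$ by at most $\mu/2$ in norm, so
\begin{equation}\label{coercive}
\operatorname{Re}\ag{e^{2\gamma_*|\cdot|}V,\cB V}\ge\tfrac\mu2\norm{e^{\gamma_*|\cdot|}V}_{\ell^2}^2
\end{equation}
for finitely supported $V$.

For a bounded measurable $v(\xi,k)$ with compact support in $\xi$, define
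\[
\cJ v(y)=(2\pi)^{-d/2}\sum_ke^{ik\cdot\theta}\int e^{i\xi_k\cdot y}v(\xi,k)\,d\xi .
\]
Plancherel's theorem and the Fourier expansion of $B$ give
\begin{equation}\label{synth}
\norm{\cJ v}_{L^2}\le\sum_k\norm{v(\cdot,k)}_{L^2},\qquad \cL\cJ v=\cJ(Hv),
\end{equation}
the identity being valid when $v$ has finite support in $k$.

For $m=1$, the homogenized matrix is given by the variational formula \cite{JKO}
\begin{equation}\label{Ahat}
\widehat A\xi\cdot\xi=\inf_w\ag{V,\cB V},\qquad V(k)=\xi\one_{\{0\}}(k)+w(k)M^Tk,
\end{equation}
where $w:\Z^N\to\C$ ranges over finitely supported sequences.

\subsection{Regular points}
Fix an energy $\lambda\in\R$. Write $T=T(\xi)=H(\xi)-\lambda$ and $\norm{u}_\gamma=\sup_ke^{-\gamma|k|}|u(k)|$. Below, $0<\gamma\le\gamma_*/2$ and $\Lambda\ge1$.

\begin{definition}
A point $\xi$ is \emph{$(\gamma,\Lambda)$-regular} if every finitely supported $u$ satisfies
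\[
|u(0)|\le\Lambda\norm{Tu}_\gamma+\tfrac12\norm{u}_\gamma .
\]
\end{definition}

Regularity is preserved when $\gamma$ decreases. By \eqref{Hbound}, regularity of $\xi_n$ is the same estimate for $T(\xi)$, centered at the site $n$.

\begin{lemma}\label{lem_ell}
Let $0<b<1$ and let $L$ be large. Suppose that $e^{-L^b}\le\kappa\le1$, that $|\lambda|\le\mu\kappa^2/4$, and that $|\xi_k|\ge\kappa$ for all $k\in Q_L$. Then $\xi$ is $(\gamma_*/2,e^L)$-regular.
\end{lemma}

\begin{proof}
The matrix $H_L-\lambda$ is positive definite. For a unit vector $a\in\C^m$, let $g=(H_L-\lambda)^{-1}(a\one_{\{0\}})$ and $X=\norm{e^{\gamma_*|\cdot|}\sD g}_{\ell^2}$. Testing the equation with $e^{2\gamma_*|\cdot|}g$ and using \eqref{coercive} gives $\frac\mu4X^2\le|g(0)|\le X/|\xi|$. Hence $X\le C/|\xi|$. Since $|\xi_k|\le|\xi|+C|k|$, we get
\[
|g(k)|\le C\kappa^{-2}e^{-\gamma_*|k|},\qquad |Tg(k)|\le C\kappa^{-1}|k|e^{-\gamma_*|k|}\quad\text{for }k\notin Q_L .
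\]
The lemma follows from $\ag{a,u(0)}=\ag{g,Tu}-\sum_{k\notin Q_L}\ag{Tg(k),u(k)}$.
\end{proof}

\begin{lemma}\label{lem_iter}
Let $\cA\subset\Z^N$ be finite, and suppose that $\xi_n$ is $(\gamma,\Lambda)$-regular for all $n\in\cA$. Let $z\in\C$ with $|z-\lambda|\le1/(4\Lambda)$. For finitely supported $u$, set
\[
\Theta(n)=4\Lambda\sup_ke^{-\gamma|n-k|}|(H-z)u(k)|+\sup_{k\notin\cA}e^{-\gamma|n-k|}|u(k)| .
\]
Then $|u(n)|\le\Theta(n)$ for all $n$. If moreover $|\xi|\le L^2$ and $\chi=\one_{Q_r}$ for an integer $1\le r\le L$, then
\begin{equation}\label{cut}
\norm{H(\chi u)-\chi Hu}_{\ell^1}\le CL^{N+4}\max_{|n|=r}\Theta(n).
\end{equation}
\end{lemma}

\begin{proof}
Note that $\Theta(k)\le e^{\gamma|n-k|}\Theta(n)$, and that $|u|\le\Theta$ outside $\cA$. Let $X=\max_n(|u(n)|-\Theta(n))_+$. For $n\in\cA$, regularity gives
\[
|u(n)|\le\tfrac14\Theta(n)+\tfrac34\sup_ke^{-\gamma|n-k|}|u(k)|\le\Theta(n)+\tfrac34X .
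\]
Thus $X=0$.

The left side of \eqref{cut} is at most $\sum|H(k,l)||u(l)|$, summed over the pairs with exactly one of $k,l$ in $Q_r$. A shortest lattice path from $k$ to $l$ contains a site $n$ with $|n|=r$, so $|u(l)|\le e^{\gamma|k-l|}\Theta(n)$. Also $|H(k,l)|\le CL^4|k-l|e^{-\rho|k-l|}$ by \eqref{Hbound}. Summing gives \eqref{cut}.
\end{proof}

Suppose that $\xi_n$ is $(\gamma,\Lambda)$-regular for all $n$ in a set $\cA\subset Q_L$. Then Lemma \ref{lem_iter} yields
\begin{equation}\label{lower}
\norm{u}_{\ell^2}\le4\Lambda(3L)^{N/2}\norm{Tu}_{\ell^2}\qquad\text{for all $u$ supported in }\cA .
\end{equation}

\subsection{Semi-algebraic sets and Cartan's lemma}
A set has \emph{complexity at most $D$}, where $D\ge2$, if it is a Boolean combination of sign conditions on at most $D$ real polynomials of degree at most $D$. In a bounded number of variables, quantifier elimination and cylindrical decomposition have polynomial complexity \cite[Chapters 11 and 14]{BPR}. We use the following consequences for sets and functions of complexity at most $D$.

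(S1) A subset of a line is a union of at most $D^C$ intervals and points.

(S2) The domain of a function of one variable splits into at most $D^C$ points and open intervals. On each interval the function is smooth, and its first two derivatives have constant sign ($+$, $-$ or $0$). These derivatives have complexity at most $D^C$.

(S3) A bounded subset of the plane is a union of at most $D^C$ cells. A cell is a point, a vertical segment, the graph of a smooth function over an open interval, or the band strictly between two such graphs. The functions have complexity at most $D^C$.

We also need Cartan's estimate \cite[Lecture 11]{Le}, in the following form. Let $f$ be holomorphic on $\{|t-t_0|\le r\}$ with $|f|\le e^h$, where $t_0\in\R$ and $h\ge1$. Suppose that $|f(t_1)|\ge e^{-h}$ for some $t_1$ with $|t_1-t_0|\le r/20$. Then, with absolute constants,
\begin{equation}\label{cartan}
\big|\{t\in\R:|t-t_0|\le r/20,\ |f(t)|\le e^{-s}\}\big|\le Cr\,e^{-cs/h}\qquad\text{for }s>0 .
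\end{equation}

\section{Counting resonances}\label{sec_count}

Put $\beta=\max\{26/27,\,1-1/(2d)\}$. The goal of this section is the following bound.

\begin{proposition}\label{prop_count}
Let $Y\subset\{\xi\in\R^d:|\xi|\le D\}$ have complexity at most $D$ and contain no segment of length $\eta$. If $K\ge1$ and $3\eta<c_0(2K)^{-\tau}$, then for every $\xi\in\R^d$,
\[
\#\{k\in Q_K:\xi_k\in Y\}\le CD^CK^\beta .
\]
\end{proposition}

The set $Y$ may have interior, so the points $\xi_k$ need not lie on a curve. The first lemma shows that they nevertheless fall into a few exactly convex families.

\begin{lemma}\label{lem_convex}
Let $Y\subset\R^2$ be bounded, of complexity at most $D$, and contain no segment of length $\eta$. Let $X\subset Y$ be a finite set whose points are more than $3\eta$ apart. Then $X$ is a union of at most $D^C$ sets, each lying on the graph of a strictly convex or strictly concave function.
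\end{lemma}

\begin{proof}
By (S2) and (S3), we may assume that $Y$ is one cell and that each function defining it is convex or concave. A convex cell contains at most one point of $X$. A graph that is not a segment is strictly convex or strictly concave. It remains to consider a band $\{f(x_1)<x_2<g(x_1)\}$ that is not convex. Distinct points of $X$ then have distinct first coordinates.

Suppose that $f$ is concave and $g$ is convex, and let $P,P'\in X$ be distinct. On the compact interval between their first coordinates, some affine function lies strictly between $f$ and $g$. So $P$ and $P'$ are joined in $Y$ by three segments, and $|P-P'|\le3\eta$. Hence $X$ has at most one point.

Suppose that $f$ and $g$ are both convex, and take $P,P',P''\in X$ ordered from left to right. The segments $PP'$ and $P'P''$ lie above the graph of $f$ but are not contained in $Y$. Each therefore contains a point of the closed epigraph of $g$. This epigraph is convex and does not contain $P'$, so $P'$ lies strictly below the chord joining these two points. Thus the slope of $PP'$ is smaller than that of $P'P''$, and $X$ lies on a strictly convex graph. The case where $f$ and $g$ are both concave is symmetric.
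\end{proof}

The next lemma reduces to Jarn\'ik's bound when $r=2$. The choice of a short and nearly flat arc in its proof goes back to \cite{Ja,An}.

\begin{lemma}\label{lem_jarnik}
Let $\pi:\R^4\to\R^2$ be linear, and let $\cS\subset\Z^4$ be a finite set of affine dimension $r\ge1$. Suppose that $\pi$ maps $\cS$ injectively into the graph of a strictly convex function, and that $\conv(\cS-\cS)$ contains at most $\cN$ integer points. Then
\[
\#\cS\le C\cN^{\beta_r},\qquad \beta_r=\tfrac12(1-3^{1-r})\le\tfrac{13}{27},
\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
We use induction on $r$. If $r=1$, then $\#\cS\le2$. Let $r\ge2$, $n=\#\cS$ and $P=\lceil\cN^{3^{1-r}}\rceil$. Since $3^{1-r}\le\beta_r$, we may assume $n\ge3P$.

Let $\Pi=\conv\pi(\cS)$. By John's theorem, we may choose affine coordinates in which $\Pi$ has area $1$ and perimeter at most $C$. Take $P$ disjoint groups of $\lfloor n/P\rfloor$ consecutive vertices. The polygonal arcs that they span have total length at most $C$ and total turning angle at most $2\pi$. So one of them has length and turning angle at most $C/P$, and it lies in a rectangle of area at most $CP^{-3}$. Let $\cS'\subset\cS$ be the corresponding set, and let $n'=\#\cS'\ge n/(2P)$.

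If $\cS'$ has affine dimension less than $r$, induction gives $n\le CP\cN^{\beta_{r-1}}\le C\cN^{\beta_r}$.

Otherwise, the symmetric convex bodies $\cK=\conv(\cS-\cS)$ and $\cK'=\conv(\cS'-\cS')$ span the same rational subspace $W$. Normalize volume on $W$ so that $W\cap\Z^4$ has covolume $1$. Let $\varphi(x)$ be the $(r-2)$-dimensional volume of $\cK\cap\pi^{-1}(x)$, normalized so that $\vol\cK=\int\varphi$. For any $x\in\pi\cK$ we have $\cK\supset\frac12\cK+\frac12(\cK\cap\pi^{-1}(x))$. Hence $\varphi\ge2^{2-r}\varphi(x)$ on a translate of $\frac12\pi\cK$. Since $|\pi\cK|\ge|\Pi|=1$, it follows that $\max\varphi\le C\vol\cK$. As $\cK'\subset\cK$ and $|\pi\cK'|\le CP^{-3}$, we obtain
\[
\vol\cK'\le CP^{-3}\vol\cK .
\]

Van der Corput's theorem gives $\vol\cK\le C\cN$. The integer points of $\cK'$ span $W$, so Blichfeldt's inequality gives $\#(\cK'\cap\Z^4)\le C\vol\cK'$; see \cite{GL} for both. Distinct chords of a strictly convex graph, oriented from left to right, are distinct vectors. Therefore
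\[
n'(n'-1)\le\#(\cK'\cap\Z^4)\le CP^{-3}\cN .
\]
This gives $n\le C(\cN/P)^{1/2}\le C\cN^{\beta_r}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_count}]
By \eqref{dioph}, the points $\xi_k$, $k\in Q_K$, are more than $3\eta$ apart. Since $M$ has rank $d$, any ball of radius $CD$ contains at most $CD^dK^{N-d}$ of the points $\xi_k$ with $k\in Q_{2K}$. This settles the case $N=d$.

Let $N=d+1$; we may assume that $K$ is large. At least $cK^{1/2}$ vectors $l$ with $|l|\le K^{1/2}/2$ satisfy $|M^Tl|\le C$. By the pigeonhole principle, there is $l\ne0$ with $|l|\le K^{1/2}$ and $|M^Tl|\le CK^{-1/(2d)}$. To each $k\in Q_K$ with $\xi_k\in Y$, attach the sites $k+jl$ for $0\le j<K^{1/(2d)}$. They belong to a set of at most $CD^dK$ sites. By (S1), a line meets $Y$ in at most $D^C$ intervals, and each of these contains at most one $\xi_k$ with $k\in Q_K$. So each site is attached to at most $D^C$ values of $k$. The number of such $k$ is therefore at most $CD^CK^{1-1/(2d)}$.

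Let $N=d+2$, with the first four rows of $M$ in a plane. They span that plane, and the other $d-2$ rows are linearly independent modulo it. Thus $|\xi_k|\le D$ leaves at most $CD^{d-2}$ choices for the last $d-2$ coordinates of $k$. Fix them. The points $\xi_k$ then lie in an affine plane, where we apply Lemma \ref{lem_convex}. For each of the resulting sets $\cS\subset\Z^4$,
\[
\conv(\cS-\cS)\subset\{x:|x|\le2K,\ |\pi x|\le2D\},
\]
where $\pi$ is the rank-two map given by the four rows. The set on the right has at most $CD^2K^2$ integer points. Lemma \ref{lem_jarnik} gives $\#\cS\le C(DK)^{26/27}$.
\end{proof}

\section{Estimates at all scales}\label{sec_msa}

We fix the parameters in the following order. Choose $C_1=C_1(d,N)\ge1$ so that, for $D=L^{2N+1}$ and $L$ large, the bound in Proposition \ref{prop_count} is at most $L^{C_1}K^\beta$. Put
\[
b=\frac{1+\beta}2,\qquad\alpha=\frac{1-\beta}{2C_1+12},
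\]
and choose an integer $p$ with $\alpha^{1/p}>b$. Finally take $L_0$ large, and set
\[
L_j=L_0^{\alpha^{-j/p}},\qquad\gamma_j=32^{-j}\gamma_*/2,\qquad\eta_j=\exp(-L_j^{2\alpha^2}),\qquad\lambda_0=\tfrac\mu4\exp(-2L_{3p}^b).
\]
Note that $L_{j-p}=L_j^\alpha$, $L_{j-1}=L_j^{\alpha^{1/p}}$ and $\gamma_j\ge c(\log L_j)^{-C}$. All inequalities between fixed powers of the scales and their exponentials are ensured by the choice of $L_0$.

\begin{theorem}\label{thm_msa}
For every $\lambda\in[-\lambda_0,\lambda_0]$ there are sets $Y_j\subset\{|\xi|\le L_j^2\}$, $j\ge0$, with the following properties.

{\rm(a)} $Y_j$ has complexity at most $L_j^{2N+1}$.

{\rm(b)} Every $\xi\notin Y_j$ is $(\gamma_j,e^{L_j})$-regular.

{\rm(c)} Every line meets $Y_j$ in a set of length at most $\eta_j$.
\end{theorem}

By Proposition \ref{prop_count}, properties (a) and (c) at level $j$ imply, for every $\xi$,
\begin{equation}\label{count}
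\#\{k\in Q_K:\xi_k\in Y_j\}\le L_j^{C_1}K^\beta\qquad\text{if }1\le K\le\eta_j^{-1/(2\tau)} .
\end{equation}

\subsection{Construction of the singular sets}
For $j\le3p$, put
\[
Y_j=Z_j=\{\xi:|\xi_k|<\exp(-L_j^b)\text{ for some }k\in Q_{L_j}\}.
\]
For $j>3p$, let
\[
Z_j=\{|\xi|\le L_j^2:\ \norm{T(\xi)u}_{\ell^2}<\exp(-L_j^b)\norm{u}_{\ell^2}\text{ for some $u$ supported in }Q_{L_j}\}.
\]
Put $h_j=2\lceil5L_{j-1}\rceil$ and $n_j=\lfloor L_j/h_j\rfloor$. Consider the $n_j$ shells
\[
\{k:ih_j<|k|\le(i+1)h_j\},\qquad0\le i<n_j .
\]
Call a shell \emph{bad} for $\xi$ if it contains a site $k$ with $\xi_k\in Y_{j-1}$. Define $Y_j$ as the union of $Z_j$ and the set of $|\xi|\le L_j^2$ for which more than half of the shells are bad.

\begin{proof}[Proof of Theorem \ref{thm_msa}{\rm(a)}]
For $u$ supported in $Q_{L_j}$ we have $\norm{Tu}^2_{\ell^2}=\ag{u,Su}$, where
\begin{equation}\label{defS}
S(k,l)=\sum_{n\in\Z^N}T(k,n)T(n,l),\qquad k,l\in Q_{L_j}.
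\end{equation}
By \eqref{Hbound}, the entries of $S$ are polynomials in $\xi$ of degree at most $4$. A Hermitian matrix is nonnegative exactly when the elementary symmetric functions of its eigenvalues are nonnegative. So $Z_j$ is described by at most $CL_j^N$ polynomials of degree at most $CL_j^N$.

By recursion, $Y_j$ is a Boolean combination of the sets $Z_i-M^Tk$ and $\{|\xi_k|\le L_i^2\}$, with $i\le j$ and $|k|\le2L_j$. This involves at most $C(j+1)L_j^{2N}\le L_j^{2N+1}$ polynomials.
\end{proof}

\subsection{Regularity outside the singular sets}

\begin{proof}[Proof of Theorem \ref{thm_msa}{\rm(b)}]
For $j\le3p$, apply Lemma \ref{lem_ell} with $\kappa=\exp(-L_j^b)$. For $|\xi|>L_j^2$, apply it with $\kappa=1$. So let $j>3p$, $|\xi|\le L_j^2$ and $\xi\notin Y_j$, and assume (b) at level $j-1$.

Write $L=L_j$, $h=h_j$, $n=n_j$, $\gamma=\gamma_{j-1}$ and $\gamma'=\gamma/32$. For finitely supported $u$, put
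\[
F=\norm{Tu}_{\gamma'},\qquad\Phi(r)=\sup_ke^{-\gamma(|k|-r)_+}|u(k)| .
\]
The function $\Phi$ is nondecreasing.

Let $\cA=\{r<|k|\le r+h\}$ be a shell that is not bad, and let $r'=r+h/2$. On $\{|k|=r'\}$, the function $\Theta$ of Lemma \ref{lem_iter}, with $z=\lambda$, satisfies
\[
\Theta\le4e^{L_{j-1}}e^{L/2}F+e^{-\gamma h/2}\Phi(r+h).
\]
Since $\xi\notin Z_j$, we have $\norm{v}_{\ell^2}\le e^{L^b}\norm{Tv}_{\ell^2}$ for $v=\one_{Q_{r'}}u$. Together with \eqref{cut}, this gives
\[
\max_{Q_{r'}}|u|\le CL^{N+4}e^{L^b}\big(e^{L_{j-1}+L/2}F+e^{-\gamma h/2}\Phi(r+h)\big).
\]
For $|k|>r'$ we have directly $e^{-\gamma(|k|-r)}|u(k)|\le e^{-\gamma h/2}\Phi(r+h)$. Because $\alpha^{1/p}>b$, we also have $CL^{N+4}e^{L^b}\le e^{\gamma h/4}$. Therefore
\[
\Phi(r)\le e^{3L/4}F+e^{-\gamma h/4}\Phi(r+h).
\]

Across a bad shell we use only $\Phi(r)\le\Phi(r+h)$. At least $n/2$ shells are not bad, and $L/2\le nh\le L$. Hence
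\[
|u(0)|\le\Phi(0)\le ne^{3L/4}F+e^{-\gamma L/16}\Phi(L).
\]
Finally $\Phi(L)\le e^{\gamma'L}\norm{u}_{\gamma'}$ and $e^{-\gamma L/32}\le1/2$. So $\xi$ is $(\gamma_j,e^L)$-regular.
\end{proof}

\subsection{The singular sets contain no long segments}
We prove (c) by induction on $j$, together with the bound
\begin{equation}\label{Zj}
|Z_j\cap\ell|\le\exp(-L_j^{3\alpha})\qquad\text{for every line }\ell .
\end{equation}
For $j\le3p$ both are clear, since $Z_j$ is a union of at most $(3L_j)^N$ balls of radius $\exp(-L_j^b)$. Let $j>3p$, assume both at all lower levels, and write $L=L_j$.

\begin{lemma}\label{lem_cartan}
The bound \eqref{Zj} holds at level $j$.
\end{lemma}

\begin{proof}
Parametrize $\ell$ by arclength as $\xi(t)$, and let $S(t)$ be the matrix \eqref{defS}. Put
\[
\Lambda=\exp(L_{j-3p})=\exp(L^{\alpha^3}),\qquad r=\Lambda^{-4}.
\]
Fix $t_0$ with $\xi(t_0)\in Z_j$. Split $Q_L$ into $\cA_0=\{k:\xi(t_0)_k\in Y_{j-3p}\}$ and its complement $\cA_1$, and write $S$ in the corresponding blocks. By \eqref{count},
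\[
q:=m\,\#\cA_0\le L^{\beta+\alpha}.
\]

By \eqref{lower}, $S_{11}(t_0)\ge2\Lambda^{-3}$; in particular $q\ge1$, since $\xi(t_0)\in Z_j$. For complex $t$ with $|t-t_0|\le r$ we have $\norm{S}+\norm{S'}\le L^C$, and so $\norm{S_{11}(t)^{-1}}\le\Lambda^3$. Thus the $q\times q$ matrix
\[
G(t)=S_{00}-S_{01}S_{11}^{-1}S_{10}
\]
is holomorphic in this disc, with $\norm{G}\le\Lambda^4$. For real $t$ it is nonnegative, and
\begin{equation}\label{schur}
\ag{u,Su}=\ag{u_0,Gu_0}+\ag{w,S_{11}w},\qquad w=u_1+S_{11}^{-1}S_{10}u_0 ,
\end{equation}
where $u_0,u_1$ are the restrictions of $u$ to $\cA_0,\cA_1$.

By (c) at level $j-p$, the set of $t$ such that $\xi(t)_k\in Y_{j-p}$ for some $k\in Q_L$ has length at most
\[
(3L)^N\exp(-L^{2\alpha^3})<r/10 .
\]
Pick a real $t_1$ outside this set with $|t_1-t_0|\le r/20$. By \eqref{lower}, $S(t_1)\ge\exp(-3L^\alpha)$. By \eqref{schur} with $w=0$, the same lower bound holds for $G(t_1)$. So $f=\det G$ satisfies the hypotheses of \eqref{cartan} with $h=4L^{\beta+2\alpha}$.

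Now let $t$ be real, with $|t-t_0|\le r/20$ and $\xi(t)\in Z_j$. There is a unit vector $u$ with $\ag{u,Su}<\exp(-2L^b)$. By \eqref{schur} we have $\norm{w}\le1/2$, and hence $\norm{u_0}\ge\Lambda^{-4}/2$. The least eigenvalue of $G(t)$ is therefore at most $4\Lambda^8\exp(-2L^b)$, and
\[
|f(t)|\le4\Lambda^{8+4q}\exp(-2L^b)\le\exp(-L^b).
\]
Since $b\ge\beta+6\alpha$, estimate \eqref{cartan} shows that these $t$ form a set of length at most $Cr\exp(-cL^{4\alpha})$. The set $Z_j\cap\ell$ is covered by $CL^2/r$ intervals of radius $r/20$ centered in it, and \eqref{Zj} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_msa}{\rm(c)}]
We claim that
\begin{equation}\label{tree}
Y_j\subset\bigcup_{j-p<i\le j}\ \bigcup_{|k|\le2L}(Z_i-M^Tk).
\end{equation}
Suppose that $\xi\in Y_j$ is not in the right side. A point of $Y_i\setminus Z_i$ has more than $n_i/2$ bad shells. Taking every second one, we find at least $L_i/(60L_{i-1})$ sites of $Q_{L_i}$ that are more than $10L_{i-1}$ apart and correspond to points of $Y_{i-1}$.

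Apply this to $\xi$, then to each of the points found, and so on for $p$ generations. The descendants of a site of level $i-1$ stay within distance $2L_{i-1}$ of it, so different branches never meet. We obtain at least $60^{-p}L^{1-\alpha}$ sites $k\in Q_{2L}$ with $\xi_k\in Y_{j-p}$. By \eqref{count} there are at most $L^{C_1\alpha}(2L)^\beta$ such sites. This is a contradiction, because $(C_1+1)\alpha<1-\beta$.

By \eqref{tree} and \eqref{Zj}, a line meets $Y_j$ in length at most $p(5L)^N\exp(-L^{3\alpha^2})\le\eta_j$. The induction is complete.
\end{proof}

\section{Absolute continuity}\label{sec_ac}

Let $\hat f,\hat g$ be $C^1$ functions supported in $\{|\xi|\le a\}$, and put $\cN=\norm{\hat f}_{C^1}\norm{\hat g}_{C^1}$. In this section constants may depend on $a$, but not otherwise on $f$ and $g$. Let $\nu$ be the spectral measure defined by $\int\phi\,d\nu=\ag{g,\phi(\cL)f}$. Let $P_\delta$ be the Poisson kernel on $\R$, and let $I=(-\lambda_0/2,\lambda_0/2)$.

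For small $\delta>0$, let $j$ be the largest index with $L_j\le\frac1{10}\log(1/\delta)$, and set
\[
R=\big\lceil(\log1/\delta)^{(C_1+3)/(1-b)}\big\rceil .
\]
Then $L_j\ge(\log1/\delta)^{1/2}$, and consequently
\begin{equation}\label{level}
e^{L_j}\le\delta^{-1/10},\qquad\gamma_j\ge(\log1/\delta)^{-1},\qquad\eta_j\le\exp(-(\log1/\delta)^{\alpha^2}).
\end{equation}
Define a finite measure $\nu_R$ by
\begin{equation}\label{nuR}
\int\phi\,d\nu_R=\sum_{k\in Q_R}e^{ik\cdot\theta}\int\big\langle\hat g(\xi_k),\,\phi(H_R(\xi))(k,0)\,\hat f(\xi)\big\rangle\,d\xi .
\end{equation}

\subsection{Approximation by a truncation of logarithmic size}

\begin{lemma}\label{lem_approx}
For $\delta'\in\{\delta,\delta/2\}$ we have $|(\nu-\nu_R)*P_{\delta'}|\le C\cN\delta^3$ on $I$.
\end{lemma}

\begin{proof}
Let $z=\lambda\pm i\delta'$ with $\lambda\in I$, and let $|\xi|\le a$. For a unit vector $\omega\in\C^m$, put
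\[
u=(H_R-z)^{-1}(\omega\one_{\{0\}}),\qquad\varrho=(H-z)u-\omega\one_{\{0\}} .
\]
Then $\norm{u}_{\ell^2}\le2/\delta$. The residual $\varrho$ vanishes on $Q_R$, and $|\varrho|\le R^C/\delta$.

By \eqref{count}, at most $L_j^{C_1}R^\beta\le R^b$ sites $k\in Q_R$ have $\xi_k\in Y_j$. So some shell $\cA=\{r<|k|\le r+h\}\subset Q_R$, with $r\ge0$ an integer and $h\ge R^{1-b}/10$ an even integer, contains none of them. By \eqref{level}, Lemma \ref{lem_iter} applies to $\cA$ and $z$, and $\gamma_jh\ge(\log1/\delta)^2$. Since $(H-z)u$ vanishes on $\cA$, we get $\Theta\le R^C\delta^{-2}e^{-\gamma_jh/2}$ on $\{|k|=r+h/2\}$.

Let $v=\one_{Q_{r+h/2}}u$. By \eqref{cut},
\[
(H-z)v=\omega\one_{\{0\}}+\varrho',\qquad\norm{\varrho'}_{\ell^1}\le\delta^7 .
\]
Then $(H_R-z)(u-v)=-\one_{Q_R}\varrho'$, so $\norm{u-v}_{\ell^2}\le2\delta^6$. It follows that
\[
|\varrho|=|\varrho'+(H-z)(u-v)|\le\delta^5 .
\]
For $|k|>2R$ we also have $|\varrho(k)|\le R^C\delta^{-1}e^{-\rho|k|/4}$ by \eqref{Hbound}. Therefore $\sum_k\sup_{\xi,\omega}|\varrho(k)|\le\delta^4$.

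Now let $U(\xi,k)=(H_R(\xi)-z)^{-1}(k,0)\hat f(\xi)$. By \eqref{synth},
\[
\norm{(\cL-z)\cJ U-f}_{L^2}\le\delta^4\norm{f}_{L^2}.
\]
Hence $\norm{\cJ U-(\cL-z)^{-1}f}_{L^2}\le2\delta^3\norm{f}_{L^2}$. Since $\ag{g,\cJ U}=\int(E-z)^{-1}d\nu_R(E)$, the lemma follows by subtracting the estimates for the two signs.
\end{proof}

\subsection{Regularity of the truncated measure}

\begin{lemma}\label{lem_bv}
We have $\norm{\nu_R*(P_\delta-P_{\delta/2})}_{L^1(I)}\le\cN R^C(\delta^{1/3}+\eta_j)$.
\end{lemma}

\begin{proof}
By Fubini's theorem, it suffices to treat the contribution to \eqref{nuR} of one line $\xi(t)$, $|t|\le a$, parametrized by arclength. Let $\Delta(t,z)=\det(z-H_R(\xi(t)))$. If $E$ is a root of multiplicity $s$, its eigenprojection is
\[
\Pi=s\,\frac{\partial_z^{s-1}\operatorname{adj}(z-H_R)}{\partial_z^s\Delta}\bigg|_{z=E}.
\]
So the eigenvalues, and the real and imaginary parts of the entries of the eigenprojections, are semi-algebraic functions of $t$ of complexity at most $R^C$.

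By (S1)--(S3), the contribution of the line is a sum of at most $R^C$ measures, each the image of $w(t)\,dt$ under an eigenvalue branch $E(t)$ on an interval $J$. Here
\[
w(t)=\sum_{k\in Q_R}e^{ik\cdot\theta}\ag{\hat g(\xi(t)_k),\Pi(t)(k,0)\hat f(\xi(t))}.
\]
We may arrange that on $J$ the branch $E$ is smooth, and that $E'$ and the real and imaginary parts of the entries of $\Pi$ are monotone. Since these entries are bounded by $1$,
\[
\sup_J|w|+\operatorname{Var}_Jw\le\cN R^C .
\]
We may also arrange that one of the following three cases holds throughout $J$.

\emph{Case 1: $|E|>\lambda_0$.} Since $P_\delta(s)\le C\delta$ for $|s|\ge\lambda_0/2$, the contribution is at most $\cN R^C\delta$.

\emph{Case 2: $|E'|\ge\delta^{1/2}$.} The image measure has density $\varphi=w/|E'|$, read at $E(t)$. As $E'$ is monotone, $\norm{\varphi}_{L^1}+\operatorname{Var}_\R\varphi\le\cN R^C\delta^{-1/2}$. Integrate the inequality
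\[
\norm{\varphi(\cdot+s)-\varphi}_{L^1}\le\min\{|s|\operatorname{Var}_\R\varphi,\ 2\norm{\varphi}_{L^1}\}
\]
against $P_\delta$ and $P_{\delta/2}$. This bounds the contribution by $\cN R^C\delta^{1/2}\log(1/\delta)$.

\emph{Case 3: $|E|\le\lambda_0$ and $|E'|<\delta^{1/2}$.} Then $|E(t)-\lambda|\le2a\delta^{1/2}$ on $J$ for some $\lambda\in[-\lambda_0,\lambda_0]$. Apply Theorem \ref{thm_msa} at this energy. Outside a set of $t$ of length at most $(3R)^N\eta_j$, no $\xi(t)_k$ with $k\in Q_R$ lies in $Y_j$.

For such $t$, let $u$ be a unit vector in the range of $\Pi(t)$. Then $(H-E(t))u$ vanishes on $Q_R$ and is bounded by $R^C$. Lemma \ref{lem_iter}, with $\cA=Q_R$ and $z=E(t)$, gives
\[
|u(0)|\le4e^{L_j}R^Ce^{-\gamma_jR}\le\delta .
\]
Hence $|\Pi(t)(k,0)|\le\delta$ for all $k$. Thus $\int_J|w|\le\cN R^C(\delta+\eta_j)$, and the contribution is at most twice this.
\end{proof}

\begin{proposition}\label{prop_ac}
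The measure $\nu$ is absolutely continuous on $I$. Moreover, for small $\delta$,
\begin{equation}\label{modulus}
|\nu-\nu*P_\delta|(I)\le C\cN\exp(-(\log1/\delta)^{\alpha^3}).
\end{equation}
\end{proposition}

\begin{proof}
Lemmas \ref{lem_approx} and \ref{lem_bv}, together with \eqref{level}, give
\[
\norm{\nu*P_\delta-\nu*P_{\delta/2}}_{L^1(I)}\le C\cN\exp\big(-\tfrac12(\log1/\delta)^{\alpha^2}\big).
\]
Apply this with $2^{-n}\delta$ in place of $\delta$ and sum over $n\ge0$. The functions $\nu*P_{2^{-n}\delta}$ form a Cauchy sequence in $L^1(I)$, and they converge weakly to $\nu$. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_ac}]
Take $\lambda_*=\lambda_0/2$, and let $X\subset I$ be a Borel set of measure zero. Proposition \ref{prop_ac} with $g=f$ gives $\one_X(\cL)f=0$ whenever $\hat f\in C_c^\infty$. Such $f$ are dense in $L^2$, so $\one_X(\cL)=0$. Rescaling gives the statement for $\cL_\e$.
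\end{proof}

\section{Applications}

Throughout this section $m=1$.

\subsection{Homogenization of spectral measures}
We begin with the lowest eigenvalue of the truncated matrix.

\begin{lemma}\label{lem_branch}
For large $R$ and $|\xi|\le R^{-C}$, the lowest eigenvalue $E(\xi)$ of $H_R(\xi)$ is simple. Its eigenprojection satisfies $|\Pi(\xi)(0,0)-1|\le R^C|\xi|^2$. Moreover $E(\xi)=\widehat A\xi\cdot\xi+G(\xi)$, where
\[
|G(\xi)|+|\xi||\nabla G(\xi)|\le R^C|\xi|^4+Ce^{-\gamma_*R}|\xi|^2 .
\]
\end{lemma}

\begin{proof}
The matrix $H_R(0)$ annihilates $\one_{\{0\}}$. By \eqref{dioph}, it is at least $cR^{-2\tau}$ on the orthogonal complement. Also $\norm{H_R(\xi)-H_R(0)}\le CR|\xi|$ for complex $|\xi|\le1$. By the Riesz formula, $E$ and $\Pi$ are holomorphic and bounded in a complex ball of radius $R^{-C}$.

Since $B$ is real, $H_R(-\xi)(-k,-l)=\overline{H_R(\xi)(k,l)}$ for real $\xi$. So $E(\xi)$ and $\Pi(\xi)(0,0)$ are even. Cauchy's estimates now give the lemma, provided that the quadratic part $A_R\xi\cdot\xi$ of $E$ satisfies $|A_R-\widehat A|\le Ce^{-\gamma_*R}$.

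By second-order perturbation theory, $A_R\xi\cdot\xi$ is the minimum in \eqref{Ahat} over $w$ supported in $Q_R$. Let $V_R$ be the minimizing field, so that $\norm{V_R}_{\ell^2}\le C|\xi|$. Testing the Euler--Lagrange equation with $e^{2\gamma_*|\cdot|}w$ and using \eqref{coercive} gives $\norm{e^{\gamma_*|\cdot|}V_R}_{\ell^2}\le C|\xi|$, uniformly in $R$. For $R'>R$, the restriction of $V_{R'}$ to $Q_R$ is admissible for $A_R$. Hence $0\le A_R-A_{R'}\le Ce^{-\gamma_*R}$, and we let $R'\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_tv}]
We may assume that $\e$ is small. Replace $f$ and $g$ by $f^\e=\e^{d/2}f(\e\cdot)$ and $g^\e=\e^{d/2}g(\e\cdot)$. Let $\nu$ and $\nu^0$ be the spectral measures of this pair for $\cL$ and $\cL_0$. By scaling, the left side of \eqref{tv} is the total variation $|\nu-\nu^0|(\R)$.

The Fourier transforms of $f^\e$ and $g^\e$ are supported in $\{|\xi|\le C\e\}$, and $\cN\le C\e^{-d-2}$. Thus $\nu^0$ is carried by $I$. By the Cauchy--Schwarz and Chebyshev inequalities,
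\[
|\nu|(\R\setminus I)\le C\norm{\nabla f^\e}_{L^2}\norm{\nabla g^\e}_{L^2}\le C\e^2 .
\]

Choose $\delta=\exp(-|\log\e|^{2/\alpha^3})$. The number $R$ of Section \ref{sec_ac} then satisfies $|\log\e|^2\le R\le|\log\e|^C$. By \eqref{modulus} and Lemma \ref{lem_approx}, with $a=1$,
\[
|\nu-\nu_R*P_\delta|(I)\le C\e^2 .
\]
In polar coordinates, $\nu^0$ has a density $\e^{-2}\varphi(\cdot/\e^2)$. Here $\varphi(E)=E^{d/2-1}\psi(\sqrt E)$ for $E>0$ and $\varphi(E)=0$ for $E\le0$, with $\psi$ a fixed smooth function of compact support. So $\norm{\varphi(\cdot+s)-\varphi}_{L^1}\le C|s|^{1/2}$, and
\[
|\nu^0*P_\delta-\nu^0|(\R)\le C(\delta/\e^2)^{1/2}\le C\e^2 .
\]
It remains to show that $|\nu_R-\nu^0|(\R)\le R^C\e^2$.

By \eqref{dioph}, $|M^Tk|\ge c_0R^{-\tau}\gg\e$ for $0<|k|\le R$. So only the term $k=0$ survives in \eqref{nuR}. Put $F=\overline{\widehat{g^\e}}\,\widehat{f^\e}$. By Lemma \ref{lem_branch}, $\nu_R$ is within $R^C\e^2$, in total variation, of the image of $F\,d\xi$ under $E(\xi)$. On the other hand, $\nu^0$ is the image of $F\,d\xi$ under $\widehat A\xi\cdot\xi$. Write
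\[
E(\xi)=\widehat A\Psi(\xi)\cdot\Psi(\xi),\qquad\Psi(\xi)=\xi\Big(\frac{E(\xi)}{\widehat A\xi\cdot\xi}\Big)^{1/2}.
\]
By Lemma \ref{lem_branch}, $\Psi-\mathrm{id}$ has Lipschitz constant at most $R^C\e^2$ on $\{|\xi|\le C\e\}$, and it vanishes at $0$. We have $|F|+\e|\nabla F|\le C\e^{-d}$. Hence the image of $F\,d\xi$ under $\Psi$ differs from $F\,d\xi$ in total variation by
\[
\int|F(\xi)-F(\Psi(\xi))\det\nabla\Psi(\xi)|\,d\xi\le R^C\e^2 .
\]
Taking images under $\widehat A\xi\cdot\xi$ does not increase total variation, and the proof is complete.
\end{proof}

\subsection{The wave equation for all times}

\begin{proof}[Proof of Corollary \ref{cor_wave}]
The operators $\cos(t\sqrt{\cL_\e})$ and $\cos(t\sqrt{\cL_0})$ are contractions on $L^2$, so we may assume that $\hat f\in C_c^\infty$. Put
\[
w_\e(t)=\cos(t\sqrt{\cL_\e})f-\cos(t\sqrt{\cL_0})f .
\]
By ellipticity and the spectral theorem, $\norm{w_\e(t)}_{H^1(\R^d)}\le C\norm{f}_{H^1(\R^d)}$ for all $\e$ and $t$. Take any sequences $\e_n\to0$ and $t_n\in\R$. Theorem \ref{thm_tv} shows that $\ag{g,w_{\e_n}(t_n)}\to0$ whenever $\hat g\in C_c^\infty$. Hence $w_{\e_n}(t_n)\to0$ weakly in $H^1(\R^d)$. By Rellich's compactness theorem, the convergence is strong in $L^2(\Omega)$.
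\end{proof}

\end{document}
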